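# Counting probabilities of β-ensembles on large intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take the Sine$_\beta$ process of unit density, and ask for the probability that an interval of length $s$ holds exactly $k$ points. In 1995 Dyson, and independently Fogler and Shklovskii, predicted its behavior when $k$ and $s$ grow together. For general $\beta$, only the leading order of its logarithm had been proved. We determine the probability itself up to a factor $1+o(1)$, for every $\beta>0$, whenever $k\to\infty$ and $|k-s|/\log(2+s)\to\infty$. The formula involves complete elliptic integrals and one explicit constant. It proves the prediction, and it gives theta function asymptotics for the gap probability of the thinned process. It is the scaling limit of a uniform formula for the circular ensemble, which we derive from Virasoro constraints with boundary terms.

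**Contents**

1. Introduction
2. Virasoro constraints for a circular integral
3. A concentration theorem for the resolvent
4. A differential equation for the counting probability
5. Selberg and Morris integrals and the constant of integration
6. A limit theorem for the Sine$_\beta$ process
7. Appendix: elliptic integrals

## 1 Introduction

Consider $N$ points $e^{iz_1},\dots,e^{iz_N}$ on the unit circle, distributed according to the circular $\beta$-ensemble
$$
\frac1{Z_N}\prod_{i<j}|e^{iz_i}-e^{iz_j}|^\beta\,dz_1\cdots dz_N,\qquad Z_N=(2\pi)^N\frac{\Gamma(1+\theta N)}{\Gamma(1+\theta)^N}.
$$
Here $\beta>0$ is fixed, and we set
$$
\theta=\frac\beta2,\qquad \hbar=1-\frac1\theta,\qquad g=\theta+\frac1\theta-3=\theta\hbar^2-1 .
$$
Let $P_N(k,\alpha)$ be the probability that exactly $k$ of the angles lie in $(-\alpha,\alpha)$.

We write $\mathbf K,\mathbf E$ for the complete elliptic integrals of parameter $m\in(0,1)$, that is, of modulus $\sqrt m$. Those of parameter $1-m$ are $\mathbf K',\mathbf E'$. Define
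$$
\Omega(x)=\theta x^2\Big(\frac12\log\theta x-\frac34\Big)+\frac12\Big(x+\frac\hbar2\Big)\log2\pi-\frac{g+3}{24}\log x+\varkappa .
$$
Stirling's formula gives
$$
\log\Gamma(\tfrac12+\theta x)=\Omega(x+\tfrac12)-\Omega(x-\tfrac12)+O(x^{-3}),\tag{1.1}
$$
so there is exactly one constant $\varkappa=\varkappa(\beta)$ for which
$$
\sum_{i=0}^{j-1}\log\Gamma(1+i\theta)=\Omega(j-\hbar/2)+O(j^{-2}).\tag{1.2}
$$
For $\beta=2$ it equals $\zeta'(-1)$. Finally put
$$
C_\beta=\frac{\sqrt\pi}{2}\,2^{-2g/3}\,\theta^{1+g/2}e^{4\varkappa},\qquad
Q(m,v,D)=\frac{C_\beta}{\mathbf K^{1/2}\,m^{1/8}}\Big(\frac{v^8}{mD^2}\Big)^{g/24}.
$$

The following facts are known. Part (a) is from [KS], with the limit identified in [Na]. Part (b) is from [VV1] and is needed only for Corollary 1.4.

**Proposition 1.1.** *(a) The limit $P_\beta(k;s)=\lim_{N\to\infty}P_N(k,\pi s/N)$ exists. It is the probability that the Sine$_\beta$ process of unit density has exactly $k$ points in an interval of length $s$.*

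*(b) For fixed $k$ and $s\to\infty$, $\ \log\sum_{j\le k}P_\beta(j;s)=-(\beta/16+o(1))\pi^2s^2$.*

Dyson [Dy] and Fogler and Shklovskii [FS] treated the $k$ points as a conducting fluid, and predicted the behavior of $P_\beta(k;s)$ for $1\ll k\ll s$. In the form recorded by Forrester [F2, Conjecture 4], the prediction reads
$$
\log P_\beta(k;s)\sim-\frac{\beta\pi^2s^2}{16}+\Big(\beta k+\frac\beta2-1\Big)\frac{\pi s}2+\Big\{\frac k2\Big(1-\frac\beta2-\frac{\beta k}2\Big)+\frac g4\Big\}\log s .\tag{1.3}
$$
For fixed $k$ and $\beta=1,2,4$, see [BTW]. For $k=0$ and all $\beta$, see [VV2]. When $k$ grows and $\beta$ is arbitrary, Holcomb and Valkó found the leading order of the logarithm, both for $k$ proportional to $s$ [HV1] and for $k$ large compared with $s$ [HV2]. The expansions of Borot and Guionnet [BG] are much finer, but they require a fixed macroscopic geometry and do not reach arcs of length $s/N$.

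Our main result gives the probability itself, on both sides of the mean.

**Theorem 1.2.** *Set $t=\pi s/2$, and define $\nu,m,n,D,I$ in one of the following two ways.*

*(i) Too few points: $\nu=k+\hbar/2<s$, and*
$$
\nu=s\big(\mathbf E-(1-m)\mathbf K\big),\quad n=t,\quad D=1,\quad I=\tfrac12n^2(1-m)-\nu n(\mathbf E'-m\mathbf K').
$$
*(ii) Too many points: $\nu=k-\hbar/2>s$, and*
$$
\nu=\frac{s\,\mathbf E}{\sqrt m},\quad n=\frac t{\sqrt m},\quad D=m,\quad I=\nu n(\mathbf K'-\mathbf E')-\tfrac12n^2(1-m).
$$
*Let $v=n(1-m)$. There is $v_0=v_0(\beta)$ such that, uniformly for $k\ge v_0$ and $v\ge v_0$,*
$$
P_\beta(k;s)=Q(m,v,D)\,e^{-\theta I}\Big(1+O\Big(\frac1k+\frac{\log^4v}{v}\Big)\Big).\tag{1.4}
$$

One has $v\asymp|\nu-s|/\log(2+s/|\nu-s|)$. Hence the error tends to zero as soon as $k\to\infty$ and $|k-s|/\log(2+s)\to\infty$. Two ranges are not covered: bounded $k$, and the window $|k-s|=O(\log s)$. The latter belongs to the theory of Fisher–Hartwig asymptotics; see [CMNN].

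The first corollary settles the prediction (1.3).

**Corollary 1.3.** *For $v_0\le k\le s/2$, with $\nu=k+\hbar/2$ and $t=\pi s/2$,*
$$
\begin{aligned}
\log P_\beta(k;s)={}&-\frac{\beta t^2}4+\beta\nu t-\frac{\beta\nu^2}4\Big(\log\frac{8t}\nu+\frac32\Big)+\frac g3\log t+\frac{g+3}{24}\log\frac t{2\nu}\\
&+\log\Big(C_\beta\sqrt{2/\pi}\Big)+O\Big(\frac{k^3}s+\frac1k\Big).
\end{aligned}
$$

The coefficients of $s^2$, $s$ and $\log s$ here are exactly those of (1.3). The corollary also supplies the terms depending on $k$ alone, which (1.3) omits.

Next, delete each point independently with probability $e^{-\gamma}$. For $\beta=2$ and $\gamma$ proportional to $s$, Dyson [Dy] found oscillations in the gap probability of what remains. They were analysed by Riemann–Hilbert methods in [BDIK]. The next statement describes them for every $\beta$.

**Corollary 1.4.** *Let $s\to\infty$, with $t=\pi s/2$ and with $\gamma/(\beta t)$ in a compact subset of $(0,1)$. Define $m$ and $\nu$ by $\gamma=\beta t(\mathbf E'-m\mathbf K')$ and $\nu=s(\mathbf E-(1-m)\mathbf K)$. Then*
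$$
\begin{aligned}
\sum_{k\ge0}e^{-\gamma k}P_\beta(k;s)={}&Q\big(m,t(1-m),1\big)\sqrt{\frac{2\mathbf K}{\theta\mathbf K'}}\;\exp\Big(-\frac\theta2t^2(1-m)-\frac\gamma2(\nu-\hbar)\Big)\\
&\times\sum_{j\in\mathbb Z}e^{-2\pi j^2\mathbf K/(\theta\mathbf K')+2\pi ij(\nu-\hbar/2)}\ \Big(1+O\Big(\frac{\log^4s}s\Big)\Big).
\end{aligned}
$$

These three statements are deduced in section 6 from a formula for finite $N$. Let $A=\sin^2(\alpha/2)$, and for $0\le B\le A$ define
$$
\nu=\frac N\pi\int_0^B\sqrt{\frac{B-q}{A-q}}\,\frac{dq}{\sqrt{q(1-q)}},\qquad
V=\frac N2\int_B^A\sqrt{\frac{q-B}{A-q}}\,\frac{dq}{\sqrt{q(1-q)}} .\tag{1.5}
$$
As $B$ goes from $0$ to $A$, $\nu$ increases from $0$ to $N\alpha/\pi$. So we may regard $B$ and $V$ as functions of $(A,\nu)$. Put
$$
m=\frac{B(1-A)}{A(1-B)},\quad D=\frac{1-A}{1-B},\quad n=N\sqrt{A(1-B)},\quad v=n(1-m),\quad I=2\int_\nu^{N\alpha/\pi}V(A,\nu')\,d\nu'.\tag{1.6}
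$$

**Theorem 1.5.** *Let $\nu=k+\hbar/2<N\alpha/\pi$. With the notation (1.5) and (1.6), formula (1.4) holds for $P_N(k,\alpha)$, uniformly in all $N,k,\alpha$ with $k\ge v_0$ and $v\ge v_0$.*

The proof occupies sections 2 to 5. Its starting point is the method of Adler, Borodin and van Moerbeke [ABvM, section 2]. They write the Virasoro constraints of a $\beta$-integral with terms that move the boundary. For $\beta=2$ they close the system with the KP equation, and they fix a constant of integration with an integral of Selberg type. The constraints hold for every $\beta$, but the KP equation is not available. We close the system instead with the number $k$ itself, which prescribes a period of the resolvent. This gives an approximate differential equation in $\alpha$, whose error is integrable up to the degenerate end $\alpha=\pi$.

Several other ingredients are borrowed. Integrating up to a nearly full arc is the strategy of [DIKZ] for $\beta=2$, $k=0$. Step 1 of Lemma 3.1 adapts the moment bounds of [BMP]. The expansion of loop equations in the presence of a wall follows [BEMN] and [BG]. The factor $\mathbf K^{-1/2}$ is familiar from two-cut matrix models [Ak].

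## 2 Virasoro constraints for a circular integral

Fix $N,k,\alpha$ and write $P=P_N(k,\alpha)$. Let $\mathbb E$ be the expectation conditioned on exactly $k$ points in $(-\alpha,\alpha)$. For a smooth complex function $f$ on the circle, set
$$
\partial_f=\sum_if(z_i)\frac\partial{\partial z_i},\qquad
\operatorname{div}f=\sum_if'(z_i)+\frac\beta2\sum_{i<j}\big(f(z_i)-f(z_j)\big)\cot\frac{z_i-z_j}2 .
$$

**Lemma 2.1.** *We have $\mathbb E\operatorname{div}f=\frac12\big(f(\alpha)-f(-\alpha)\big)\,\partial_\alpha\log P$. If $f(\pm\alpha)=0$, then $\mathbb E[\Phi\operatorname{div}f]=-\mathbb E\,\partial_f\Phi$ for every smooth function $\Phi$ of the points.*

*Proof:* By linearity we may take $f$ real. The substitution $z_i\mapsto z_i+\epsilon f(z_i)$ multiplies the density, Jacobian included, by $1+\epsilon\operatorname{div}f+O(\epsilon^2)$, uniformly in the points. It carries the arc to an arc of half-length $\alpha+\frac\epsilon2(f(\alpha)-f(-\alpha))$. By rotation invariance, the probability depends only on this length. Differentiating at $\epsilon=0$ gives the first statement. If $f(\pm\alpha)=0$, the arc is preserved, and the same substitution with $\Phi$ inserted gives the second. ∎

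Now pass to the coordinates $\xi_i=\tan(z_i/2)/\tan(\alpha/2)$, in which the arc is $(-1,1)$. With $\mu(x)=1-A+Ax^2$, the density is proportional to
$$
\prod_{i<j}|\xi_i-\xi_j|^\beta\prod_i\mu(\xi_i)^{-\theta(N-1)-1}.\tag{2.1}
$$
For non-real $x$ define
$$
H(x)=\sum_i\frac{1-A+Ax\xi_i}{x-\xi_i},\qquad G=\frac H\mu=\sum_i\frac1{x-\xi_i}-\frac{NAx}{\mu(x)},\qquad\Psi=(1-x^2)H .
$$
We shall often use the identities
$$
H(x)-H(x')=(x'-x)\sum_i\frac{\mu(\xi_i)}{(x-\xi_i)(x'-\xi_i)},\qquad\sum_i\frac{\mu(\xi_i)}{|x-\xi_i|^2}=-\frac{\operatorname{Im}H(x)}{\operatorname{Im}x}.\tag{2.2}
$$
Set
$$
\tilde T=(1-x^2)\,\frac{H^2+N^2A(1-A)}{\mu},\qquad T=\tilde T+\hbar(1-x^2)H'.
$$
At the zeros $\pm i\cot(\alpha/2)$ of $\mu$ one has $H=\mp iN\sqrt{A(1-A)}$. So $T$ and $\tilde T$ are holomorphic off the real axis.

A dot will denote $A(1-A)\,\partial/\partial A$ at fixed $N$ and $k$. Square brackets, as in $\Psi[x,\zeta,\zeta]$, denote divided differences. Covariances are bilinear.

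**Proposition 2.2.** *For non-real $x,x',\zeta$ the following hold.*

*(a) $\mathbb E\,T(x)=-\frac2\theta(\log P)^{\cdot}$.*

*(b) $\theta\,\mathbb E[(T(x)-T(x'))\Phi]=-\mathbb E\,\partial_{x,x'}\Phi$, where*
$$
\partial_{x,x'}=\sum_if_{x,x'}(\xi_i)\frac\partial{\partial\xi_i},\qquad f_{x,x'}(\xi)=\mu(\xi)\frac{(1-\xi^2)(x'-x)}{(x-\xi)(x'-\xi)} .
$$
*(c) $\theta\operatorname{Cov}(T(x),G(\zeta))+\mathbb E\,\Psi[x,\zeta,\zeta]$ does not depend on $x$.*

*Proof:* Let $x=\tan(z/2)/\tan(\alpha/2)$ and $W(z)=\frac12\sum_i\cot\frac{z-z_i}2$. The addition formula for the cotangent gives
$$
\operatorname{div}\Big(\frac12\cot\frac{z-\,\cdot}2\Big)=\theta\Big(W^2+\frac{N^2}4\Big)+(\theta-1)W'.\tag{2.3}
$$
Since $H=W\sin\alpha$ and $dx/dz=\mu/\sin\alpha$, the right-hand side equals $\theta\mu T/((1-x^2)\sin^2\alpha)$.

Consider the function $f_x=\sin\alpha\,(1-x\xi)/(x-\xi)$ on the circle. Up to an additive constant, it is $(1-x^2)\sin^2\alpha/\mu(x)$ times the cotangent in (2.3). Constants have zero divergence, so $\operatorname{div}f_x=\theta T(x)$. Moreover $f_x(\pm\alpha)=\mp\sin\alpha$, whatever $x$ is. Lemma 2.1, applied to $f_x$ and to $f_x-f_{x'}$, gives (a) and (b).

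As a function of $x$, $\Psi$ equals $\sum_i(1-\xi_i^2)\mu(\xi_i)/(x-\xi_i)$ plus a polynomial of degree at most two. Therefore
$$
\partial_{x,x'}G(\zeta)=\sum_i\frac{f_{x,x'}(\xi_i)}{(\zeta-\xi_i)^2}=\Psi[x,\zeta,\zeta]-\Psi[x',\zeta,\zeta].
$$
Taking $\Phi=G(\zeta)-\mathbb EG(\zeta)$ in (b) gives (c). ∎

## 3 A concentration theorem for the resolvent

In sections 3 and 4 we assume the hypotheses of Theorem 1.5, and write
$$
\delta=1-m,\qquad L=\log v .
$$
Note that $\mathbf K\asymp\log(2/\delta)$, $D=1-A\delta$ and $n^2D=N^2A(1-A)$.

The norm $\|\cdot\|_p$ refers to $\mathbb E$. Positive constants $C,c$ depend only on $\beta$, on $p$, and on a bound for $|x|$. We take $v_0$ large enough for the finitely many $p$ that occur. For non-real $x$ put
$$
\eta=|\operatorname{Im}x|,\qquad r=|1-x^2|\ge\eta,\qquad\varrho=\delta+r,\qquad\omega=\varrho/\eta\ge1,\qquad h=n\sqrt{1+\delta/r}.
$$
We write $F\prec b$ if $\|F(x)\|_p\le C\omega^Cb$ for non-real $x$ in bounded sets. In two variables, powers of both $\omega$'s are allowed. If $F$ is holomorphic and $F\prec b\varrho^{-j}$ with $b$ constant, then Cauchy's estimate gives $F'\prec b\varrho^{-j-1}$.

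Let $H_0$ be the root of
$$
H_0^2=n^2\,\frac{x^2-m}{1-x^2}
$$
with $\operatorname{Im}H_0\cdot\operatorname{Im}x<0$. It continues analytically across the two gaps $\sqrt m<|x|<1$ of the real axis. It is negative on the right-hand gap, and $|H_0|\le h$ everywhere. One checks that
$$
H_0^2+n^2D=\frac{T_0\,\mu}{1-x^2},\qquad T_0=n^2\delta=nv .
$$
In particular $H_0=H$ at the zeros of $\mu$. So $u=(H-H_0)/\mu$ is holomorphic off the real axis, and
$$
\tilde T-T_0=(1-x^2)(H+H_0)\,u .\tag{3.1}
$$
Shrinking a circle onto the cut $[-\sqrt m,\sqrt m]$ and using (7.1), we get
$$
\frac1{2\pi i}\oint_{|x|=\rho}u\,dx=\#\{i:|\xi_i|<\rho\}-\nu,\qquad\sqrt m<\rho\le1 .\tag{3.2}
$$

On the unit circle $x=e^{i\phi}$ one has
$$
\frac1{1-x^2}=\frac12+\frac i2\cot\phi,\qquad\frac{dx}{1-x^2}=-\frac{d\phi}{2\sin\phi}.\tag{3.3}
$$
There $\operatorname{Re}H_0^2\le-n^2/2$, and so $|\operatorname{Im}H_0|\asymp h$. Any $x$ in a bounded set lies within hyperbolic distance $C+C\log\omega$ of the unit circle. Harnack's inequality and (2.2) thus give
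$$
|H+H_0|\ge|\operatorname{Im}H_0|\ge c\,n\,\omega^{-C}.\tag{3.4}
$$

**Lemma 3.1.** *We have $u\prec L/\varrho$.*

*Proof:* Fix an integer $p\ge1$.

*Step 1: $\tilde T$ is nearly independent of $x$.* Let $x'=\pm i$. Since $\min_\pm|1\pm\xi|\le|x-\xi|+r$, we have $|f_{x,x'}(\xi)|\le C(r/\eta)\mu(\xi)$. Also
$$
\partial_{x,x'}T(\zeta)=(1-\zeta^2)\big[2H\,\partial_{x,x'}G+\hbar(\mu\,\partial_{x,x'}G)'\big](\zeta).
$$
By (2.2), for $\zeta\in\{x,\bar x,\pm i\}$,
$$
|\partial_{x,x'}T(\zeta)|\le C\,\Xi^2,\qquad\Xi=\frac r\eta\Big(|H(x)|+|H(i)|+\frac1\eta\Big).
$$
Let $\Delta=T(x)-T(x')$, and take $\Phi=\Delta^{p-1}\bar\Delta^p$ in Proposition 2.2(b). This gives $\mathbb E|\Delta|^{2p}\le C\,\mathbb E|\Delta|^{2p-2}\Xi^2$, hence $\|\Delta\|_{2p}\le C\|\Xi\|_{2p}$. Moreover $|T-\tilde T|\le C\Xi$ at $x$ and at $\pm i$. Setting
$$
\hat T=\operatorname{Re}\tilde T(i),\qquad R(x)=\tilde T(x)-\hat T,
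$$
we obtain $\|R(x)\|_{2p}\le C\|\Xi\|_{2p}$.

Let $Y=|\hat T|+T_0$ and $\Lambda=\|Y\|_p/T_0$, which is finite and at least $1$. From $|H|^2\le n^2+C(Y+|R|)/r$ we get
$$
\|H(x)\|_{2p}^2\le C\Lambda h^2+\frac C\eta\Big(\|H(x)\|_{2p}+\|H(i)\|_{2p}+\frac1\eta\Big).
$$
Solving this first at $x=i$ and then in general yields
$$
\|H(x)\|_{2p}\le C\Big(\sqrt\Lambda\,h+\frac1\eta\Big),\qquad\|R(x)\|_{2p}\le C\,\frac r\eta\Big(\sqrt\Lambda\,h+\frac1\eta\Big).\tag{3.5}
$$

*Step 2: the number $k$ constrains $\hat T$.* We use (3.2) with $\rho=1$. Its right-hand side is $-\hbar/2$, so the integral of $u$ over the upper half circle has bounded imaginary part. Let $\phi_0=\delta/v^2$ and $x_0=e^{i\phi_0}$.

Consider first the short arc from $1$ to $x_0$. The function $H_0/\mu$ contributes $O(1)$ there. We claim that
$$
\Big|\operatorname{Im}\int_1^{x_0}G\,dx\Big|\le C\phi_0|H(x_0)| .
$$
By (2.2), at most $C\phi_0|H(x_0)|$ points satisfy $|\xi_i-1|<\phi_0$. Each of them contributes $O(1)$ to the left side, being essentially a change of argument, and $O(1/\phi_0)$ to $H(x_0)$. By (2.2) again, the part of $H$ due to the other points is $O(|H(x_0)|)$ on the whole short arc. This proves the claim. The arc near $-1$ is treated in the same way.

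On the rest of the half circle we insert (3.1) and (3.3). Since $\hat T-T_0$ is real,
$$
|\hat T-T_0|\,\Theta\le R_1,\qquad\Theta=\int_{\phi_0}^{\pi-\phi_0}\operatorname{Im}\frac1{H+H_0}\,\frac{d\phi}{\sin\phi},
$$
where
$$
R_1=C\Big(1+\phi_0|H(x_0)|+\phi_0|H(-\bar x_0)|+\int_{\phi_0}^{\pi-\phi_0}\frac{|R|}h\,\frac{d\phi}{\sin\phi}\Big).
$$
On this range $r=2\eta$ and $\eta h\ge c$, and $\phi_0h(x_0)\le C$. So (3.5) gives
$$
\|R_1\|_{2p}\le C\sqrt\Lambda\log(2/\phi_0)\le C\sqrt\Lambda\,\mathbf KL .
$$

*Step 3: a lower bound for $\Theta$.* The integrand of $\Theta$ is positive, by (2.2). Let $\phi\in J=[\delta/2,\pi/4]$, and suppose that $|R(e^{i\phi})|\le\epsilon Y$, with $\epsilon$ a small constant. By (3.3),
$$
H^2=-n^2D+(\hat T+R)\Big(\frac12-A+\frac i2\cot\phi\Big).
$$
Put $b^2=n^2+Y/\phi$. Then $|H|+|H_0|\le Cb$ and $|\operatorname{Im}H^2|\ge(c|\hat T|-C\epsilon Y)/\phi$. Since $|\operatorname{Im}H^2|\le2|H|\,|\operatorname{Im}H|$,
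$$
b\,|\operatorname{Im}(H+H_0)|\ge c\big(h^2+|\operatorname{Im}H^2|\big)\ge c\,b^2 .
$$
Hence $\operatorname{Im}(H+H_0)^{-1}\ge c/b\ge c\sqrt{\delta/Y}$ at such $\phi$.

Let $R_2$ be the average of $|R|$ over $J$ for the measure $d\phi/\phi$, whose total mass is comparable to $\mathbf K$. By (3.5), $\|R_2\|_p\le C\sqrt\Lambda\,n$. If $R_2\le\epsilon Y/2$, the last bound holds on half of $J$, and $\Theta\ge c\,\mathbf K\sqrt{\delta/Y}$. Otherwise $|\hat T-T_0|\le Y\le CR_2$. In both cases
$$
|\hat T-T_0|\le C\sqrt{Y/\delta}\;R_1/\mathbf K+CR_2 .
$$
Since $\|\sqrt{Y/\delta}\|_{2p}=\sqrt\Lambda\,n$, we find $\|\hat T-T_0\|_p\le C\Lambda nL$.

As $T_0=nv$, this gives $\Lambda\le2+C\Lambda L/v$. So $\Lambda\le4$ for large $v$. Together with (3.5) we conclude that $\tilde T-T_0\prec nL$. The lemma follows from (3.1) and (3.4). ∎

To use (3.2) on circles through the gaps, we need to know that the inner points stay away from $\pm1$. Let
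$$
\mathcal O=\#\{i:0<1-\xi_i^2\le\tfrac34\delta\}.
$$

**Lemma 3.2.** *We have $\|\mathcal O\|_2\le Cv^{-3}$.*

*Proof:* By symmetry it suffices to count positive points. Define
$$
J_0=\{y>0:\tfrac56\delta\le1-y^2\le\tfrac78\delta\},\qquad J_1=\{y>0:0<1-y^2\le\tfrac34\delta\},\qquad x_1=1+i\delta .
$$
Both intervals have length comparable to $\delta$, and $|\mu|\asymp1$ near them. By (2.2), they contain at most $C\delta|H(x_1)|$ points. By Lemma 3.1, the $L^p$ norms of this number are $O(v)$.

Let $U=\sum_i\log|x-\xi_i|-\frac N2\log|\mu|$, the real part of a primitive of $G$. Let $U_0$ be the real part of a primitive of $H_0/\mu$. Since $H_0\le-cn$ between $J_0$ and $J_1$, and $|H_0|\le h$,
$$
\sup_{J_1}U_0\le\inf_{J_0}U_0-cv,\qquad|U_0(y+i\epsilon\delta)-U_0(y)|\le C\sqrt\epsilon\,v\quad(y\in J_0\cup J_1).
$$
Here $\epsilon$ is a small constant, and $c,C$ do not depend on it.

Let $\mathcal G$ be the event that $|H(x_1)|\le Cn$ and that $\int|u|\,|dx|\le\epsilon v$ along the segment at height $\epsilon\delta$ above $[\min J_0,1]$. By Lemma 3.1 and Markov's inequality, $\mathcal G$ fails with probability $O((L/v)^p)$.

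Suppose that $\mathcal G$ holds and $\xi_i\in J_1$. Let $U^*,H^*$ be formed from the other $N-1$ points. Removing $\xi_i$ changes differences of $U$ along the segment by $O(\log(1/\epsilon))$. Therefore
$$
U^*(y+i\epsilon\delta)\le U^*(y'+i\epsilon\delta)-cv\qquad(y\in J_1,\ y'\in J_0).
$$
We now descend to the real axis. For $0<\eta\le\epsilon\delta$, (2.2) gives
$$
\eta\,|H^*(y+i\eta)|\le Cv,\qquad\int_{J_0}|\operatorname{Im}H^*(y+i\eta)|\,dy\le Cv .
$$
Since $\partial_\eta U^*=-\operatorname{Im}(H^*/\mu)$ and $\operatorname{Im}\mu=O(\eta)$, we have
$$
-Cv\le\partial_\eta U^*\le C|\operatorname{Im}H^*|+Cv .
$$
Use the lower bound over $J_1$, and the upper bound averaged over $J_0$. Each costs $O(\epsilon v)$. So, for small $\epsilon$,
$$
\sup_{J_1}U^*\le\frac1{|J_0|}\int_{J_0}U^*\,dy-cv .\tag{3.6}
$$

The event (3.6) depends only on the other points. Given those points, an inner point $\xi_i$ has density proportional to $e^{\beta U^*}/\mu$ on $(-1,1)$, by (2.1). By Jensen's inequality, the probability that $\xi_i\in J_1$ and (3.6) holds is at most $Ce^{-cv}$ times the probability that $\xi_i\in J_0$. Summing over $i$, we find that $\mathcal O>0$ has probability at most $Cve^{-cv}+C(L/v)^p$. Take $p=20$, and use $\|\mathcal O\|_4\le Cv$ with Hölder's inequality. ∎

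## 4 A differential equation for the counting probability

Define $\sigma$ and $\ell$ by
$$
\Psi_0=(1-x^2)H_0=-n\sigma,\qquad\sigma^2=(x^2-m)(1-x^2),\qquad\ell=\frac{H_0'}{H_0}=\frac{\delta x}{\sigma^2}.
$$
For a circle through the two gaps, set
$$
\langle F\rangle=\oint F\,\frac{dx}\sigma\Big/\oint\frac{dx}\sigma,\qquad\lambda=\Big\langle\frac1{x^2-m}\Big\rangle>0 .
$$
The elliptic identities needed below are collected in the Appendix.

**Proposition 4.1.** *We have*
$$
\big(\log P-\log Q(m,v,D)+\theta I\big)^{\cdot}=O\Big((1+m\lambda)\frac{L^3}v\Big).
$$

*Proof:* *Step 1: an averaged period.* Choose a smooth probability density $w(\rho)$, supported where $\frac14\delta<1-\rho^2<\frac34\delta$, with $|w^{(l)}|\le C_l\delta^{-1-l}$. Define
$$
\Pi F=\frac1{2\pi}\int_0^{2\pi}j(\phi)\,d\phi,\qquad j(\phi)=\int w(\rho)\,F(\rho e^{i\phi})\,\rho e^{i\phi}\,d\rho .
$$
If $F$ is holomorphic across the gaps, then $\Pi F=\frac1{2\pi i}\oint F\,dx$. In particular $\Pi\ell=1$ and $\Pi(1/2\Psi_0)=-\mathbf K/\pi n$. By (3.2),
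$$
\Pi u=-\hbar/2+O(\mathcal O).\tag{4.1}
$$

For non-random $F$, holomorphic off the real axis, we claim that
$$
F\prec b/\varrho\ \Rightarrow\ |\Pi F|\le Cb\,\mathbf K,\qquad F\prec b/\varrho^2\ \Rightarrow\ |\Pi F|\le Cb/\delta .\tag{4.2}
$$
On the support, $\varrho\asymp\delta+|\sin\phi|$ and $\omega\asymp1+\delta/|\sin\phi|$. So only the range $|\sin\phi|\le\delta$ needs an argument. On holomorphic functions $\partial_\phi=i\rho\,\partial_\rho$, so integration by parts gives
$$
|j^{(l)}(\phi)|\le C_l\,\delta^{-l}\sup_\rho|F(\rho e^{i\phi})|.
$$
For $0<\phi\le\delta$, expand $j$ by Taylor's formula from $\phi=\delta$, to an order exceeding the power of $\omega$ by two. This bounds $j$ without the factor $\omega^C$. The other three end ranges are the same, and (4.2) follows.

*Step 2: the mean of $u$.* By (3.1),
$$
u=\frac{T-T_0}{2\Psi_0}-\frac\hbar2\,\ell-X,\qquad X=\frac{\mu u^2+\hbar(\mu u)'}{2H_0}\prec\frac{L^2}{n\varrho^2}.\tag{4.3}
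$$
By Proposition 2.2(a), $\bar T=\mathbb ET(x)$ is a constant. Take expectations in (4.3) and apply $\Pi$. The two terms $-\hbar/2$ cancel, and Lemma 3.2 gives
$$
(\bar T-T_0)\,\Pi\frac1{2\Psi_0}=\Pi\,\mathbb EX+O(v^{-3}).\tag{4.4}
$$
By (4.2), $\bar T-T_0=O(nL^2/v)$. Returning to (4.3), and using $n\varrho\ge v$, we get
$$
\mathbb Eu+\frac\hbar2\,\ell\prec\frac{L^2}{v\varrho}.\tag{4.5}
$$

*Step 3: the variance of $u$.* Let $\Sigma(x,\zeta)=\operatorname{Cov}(u(x),u(\zeta))$. Since $\Psi-\Psi_0\prec L$, we have $(\Psi-\Psi_0)[x,\zeta,\zeta]\prec L/\varrho(\zeta)^2$. This follows from Cauchy's estimate when $|x-\zeta|\le|\operatorname{Im}\zeta|/4$, and directly otherwise. By Proposition 2.2(c) and (4.3), there is a function $\chi(\zeta)$ with
$$
\Sigma(x,\zeta)-\frac{\chi(\zeta)-\Psi_0[x,\zeta,\zeta]}{2\theta\,\Psi_0(x)}\prec\frac{L^3}{n\varrho(x)^2\varrho(\zeta)}+\frac L{n\varrho(x)\varrho(\zeta)^2}.
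$$
Apply $\Pi$ in the variable $x$. By (4.1) and Lemma 3.2, $\Pi\Sigma\prec L/(v^3\varrho(\zeta))$. So (4.2) gives
$$
\chi(\zeta)-\langle\Psi_0[\cdot,\zeta,\zeta]\rangle\prec\frac{nL^3}{v\varrho(\zeta)}.
$$
Setting $x=\zeta$, we obtain
$$
\Sigma(\zeta,\zeta)-\Sigma_0(\zeta)\prec\frac{L^3}{v\varrho^2},\qquad2\theta\,\Sigma_0(\zeta)=\frac{\langle\sigma[\cdot,\zeta,\zeta]\rangle-\frac12\sigma''(\zeta)}{\sigma(\zeta)}.\tag{4.6}
$$
Expanding the quartic $\sigma^2$ about $\zeta$ shows that
$$
\sigma(\zeta)\,\sigma[x,\zeta,\zeta]=\sigma(x)\,\partial_x\sigma[x,\zeta]+x^2-\zeta^2 .
$$
The first term on the right has zero average. Also $-\frac12\sigma\sigma''=\frac12\sigma^2\ell^2+x^2-\frac12(1+m)$. With (7.4), we find
$$
2\theta\,\Sigma_0=\frac{\ell^2}2-\frac{\delta(\frac12+m\lambda)}{\sigma^2}.\tag{4.7}
$$

*Step 4: conclusion.* By (4.5) and (4.6), $\mathbb Eu^2-\Sigma_0-\hbar^2\ell^2/4\prec L^3/(v\varrho^2)$. Insert this and (4.5) into (4.4). Integration by parts gives $\oint(\mu\ell)'dx/H_0=\oint\mu\ell^2dx/H_0$. Hence
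$$
\bar T=T_0+\Big\langle(1-x^2)\,\mu\,\Big(\Sigma_0-\frac{\hbar^2\ell^2}4\Big)\Big\rangle+O\Big(\frac{nL^3}{\mathbf Kv^2}\Big).
$$
By (7.4), $n/(\mathbf Kv)=1/(\mathbf K\delta)\le1+m\lambda$. Proposition 2.2(a), (4.7) and $\mu=D+A(x^2-m)$ now yield
$$
(\log P)^{\cdot}=-\frac\theta2n^2\delta+\frac g8\big\langle(1-x^2)\mu\ell^2\big\rangle+\frac\delta4\Big(\frac12+m\lambda\Big)(A+D\lambda)+O\Big((1+m\lambda)\frac{L^3}v\Big).
$$
By (7.3), (7.6) and (7.5) respectively, the three main terms are the dot derivatives of
$$
-\theta I,\qquad\frac g{24}\log\frac{v^8}{mD^2},\qquad-\frac18\log m-\frac12\log\mathbf K .
$$
This ends the proof of Proposition 4.1. ∎

## 5 Selberg and Morris integrals and the constant of integration

We now let $\alpha$ increase to $\pi$, with $N$ and $k$ fixed. Put
$$
M=N-k,\qquad M_*=N-\nu=M-\hbar/2,\qquad a=\sqrt{1-A}.
$$

By (7.5), $v$ increases and $D$ decreases, so the hypotheses of Theorem 1.5 remain valid. As long as $D\ge\frac12$,
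$$
(\log v)^{\cdot}\ge\tfrac14(1+m\lambda).\tag{5.1}
$$
Since $v\le N$, eventually $D<\frac12$. From then on $m<\frac12$, $m\le2D$ and $1-A\le D$, and $\lambda$ is bounded. Then (7.5) gives
$$
(\log D)^{\cdot}\le-\tfrac12,\qquad(\log D)^{\cdot},\ (\log m)^{\cdot}=-1+O(D),\qquad(\log v)^{\cdot},\ (\log\mathbf K)^{\cdot}=O(D).\tag{5.2}
$$
At $A=1$, (1.5) reads $\nu=N(1-\sqrt{1-B})$. So $v$ increases to $M_*$. For $D<\frac12$, both $v$ and $n$ equal $M_*(1+O(D))$, and $N^2a^2\le CM^2D$.

The integrals of Selberg and Morris [F1, Chapter 4] are
$$
\mathcal S=\int_{[0,1]^M}\prod_{i<j}|y_i-y_j|^\beta dy=\prod_{j=0}^{M-1}\frac{\Gamma(1+j\theta)^2\,\Gamma(1+(j+1)\theta)}{\Gamma(2+(M+j-1)\theta)\,\Gamma(1+\theta)},
$$
$$
\begin{aligned}
\mathcal M&=\int_{[-\pi,\pi]^k}\prod_i|1+e^{iz_i}|^{\beta M}\prod_{i<j}|e^{iz_i}-e^{iz_j}|^\beta dz\\
&=(2\pi)^k\prod_{j=0}^{k-1}\frac{\Gamma(1+(2M+j)\theta)\,\Gamma(1+(j+1)\theta)}{\Gamma(1+(M+j)\theta)^2\,\Gamma(1+\theta)}.
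\end{aligned}
$$
Define
$$
P_*=\binom Nk\frac{\mathcal S\,\mathcal M}{Z_N}\,(4a)^{\theta M^2-(\theta-1)M}.
$$

**Lemma 5.1.** *If $D\le M^{-3}$, then $\log P=\log P_*+O(1/M)$.*

*Proof:* The $M$ outer angles $y_j$ lie within $\epsilon=\pi-\alpha=2a+O(a^3)$ of $\pi$. Let $Z(y)$ be the integral over the inner angles, including their interaction with the $y_j$. Hölder's inequality over the $M$ indices $j$, and rotation invariance, give $Z(y)\le\mathcal M$.

For a lower bound, let $\mathbb E_*$ refer to the normalized integrand of $\mathcal M$. Put $f(z)=\frac12\tan(z/2)$, so that $f'=f^2+\frac14$, and let $S_1=\sum f(z_i)$, $S_2=\sum f'(z_i)$. Integrate by parts twice: once along the rotation, against $S_1$, and once along $f$, using (2.3). This gives
$$
\mathbb E_*S_2=\beta M\,\mathbb E_*S_1^2,\qquad
\mathbb E_*\Big[\theta\Big(S_1^2+\frac{k^2}4\Big)+(1-\theta)S_2-\beta M\Big(S_2-\frac k4\Big)\Big]=0 .
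$$
As $M$ is large, it follows that $\mathbb E_*S_2\le CN^2/M$.

Hence the event that all $|z_i|<\pi-2\epsilon$ has probability $1-O(N^2\epsilon^2)$. On this event, Taylor's formula gives
$$
\sum_i\log\frac{|e^{iz_i}-e^{iy_j}|}{|e^{iz_i}+1|}\ge(y_j-\pi)S_1-C\epsilon^2S_2 .
$$
The event is symmetric under $z\mapsto-z$, and $S_1$ is odd. Jensen's inequality therefore gives $Z(y)\ge\mathcal M\,e^{-CN^2\epsilon^2}$.

The remaining integral over the $y_j$ is $\mathcal S\,(4a)^{M+\theta M(M-1)}e^{O(M^2a^2)}$. Finally, $N^2a^2\le C/M$. ∎

**Lemma 5.2.** *If $D\le M^{-3}$, then $\log Q-\theta I=\log P_*+O(1/k+1/M)$.*

*Proof:* Note that $\theta M^2-(\theta-1)M=\theta M_*^2-(g+1)/4$. By (5.2) and (7.3), the difference $\log Q-\theta I-\log P_*$ has dot derivative $O(M^2D)$. So it is within $O(1/M)$ of its limit as $a\to0$, and it suffices to compute that limit.

In the limit $B=\nu(N+M_*)/N^2$, $v=M_*$, $D\sim(Na/M_*)^2$ and $m\sim BD$. Hence
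$$
\log Q=\log\Big(C_\beta\sqrt{2/\pi}\Big)-\frac{g+3}{24}\log B+\frac{g+1}4\log\frac{M_*}{Na}+\frac g3\log M_*+o(1).\tag{5.3}
$$

Next, regard $\nu$ as a continuous variable. At $\nu=0$, (7.3) and (1.5) give
$$
I=-N^2\log a,\qquad\partial_\nu I=-2N\log(2/a)+o(1).
$$
Also, uniformly for $\nu$ bounded away from $N$,
$$
\partial_\nu^2I=\frac{\pi\mathbf K'}{\mathbf K}=\log\frac{16M_*^2}{a^2\nu(N+M_*)}+o(1).
$$
Integrating twice, we get $I=I_*+o(1)$, where
$$
I_*=M_*^2\log\frac{4M_*}a+N^2\log N-\frac12(N+M_*)^2\log(N+M_*)-\frac12\nu^2\log\nu .
$$

It remains to expand $P_*$. We use (1.1), (1.2) and the following two consequences of Stirling's formula and the definition of $\Omega$:
$$
\log\frac{\Gamma(1+j\theta)}{j!}=\Omega\Big(j+\frac\hbar2\Big)-\Omega\Big(j-\frac\hbar2\Big)+\Big(j+\frac12\Big)\log\theta-\frac\hbar2\log2\pi+O(1/j),
$$
$$
\Omega(x+y)+\Omega(x-y)=2\Omega(x)+\theta y^2\log\theta x+O(1/x)\qquad(y\text{ fixed}).
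$$
The denominators $\Gamma(2+(M+j-1)\theta)$ in $\mathcal S$ contribute $\Omega(M_*-\hbar)-\Omega(2M_*-\hbar/2)$, by (1.1). Collecting terms, we find, up to $O(1/k+1/M)$,
$$
\begin{aligned}
\log P_*={}&\Omega(\nu)+\Omega(N+M_*)-2\Omega(N)+6\Omega(M_*)-2\Omega(2M_*)+\frac{g+1}4\log\frac{\theta^2M_*^3}{2N}\\
&+\frac12\log\theta-\Big(M+\frac\hbar2\Big)\log2\pi+\Big(\theta M_*^2-\frac{g+1}4\Big)\log4a .
\end{aligned}
$$
Substitute the definition of $\Omega$. The multiples of $\log2\pi$ cancel, and the quadratic terms add up to $-\theta I_*$. To the same accuracy,
$$
\log P_*=-\theta I_*-\frac{g+3}{24}\log\frac{BM_*^4}4+\frac{g+1}4\log\frac{\theta^2M_*^3}{8Na}+\frac12\log\theta+4\varkappa .
$$
By the definition of $C_\beta$, the right-hand side is $-\theta I_*$ plus the main terms of (5.3). ∎

*Proof of Theorem 1.5:* Let $\mathcal D=\log P-\log Q+\theta I$. For $D\le M^{-3}$, the two lemmas give $\mathcal D=O(1/k+1/M)$. Otherwise we integrate Proposition 4.1, in the variable $\log(A/(1-A))$, until $D=M^{-3}$.

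By (5.1), the part where $D\ge\frac12$ contributes at most
$$
C\int_v^\infty\frac{\log^3y}{y^2}\,dy\le\frac{C\log^3v}v .
$$
By (5.2), the remaining part has length $O(\log M)$, and $v\asymp M$ on it. It contributes $O(\log^4M/M)$. Since the initial value of $v$ is at most $M_*$, the theorem follows. ∎

## 6 A limit theorem for the Sine$_\beta$ process

*Proof of Theorem 1.2:* We have
$$
\frac d{dm}(\mathbf E-\delta\mathbf K)=\frac{\mathbf K}2,\qquad\frac d{dm}\frac{\mathbf E}{\sqrt m}=-\frac{\mathbf K}{2m^{3/2}}.
$$
So $m$ is well defined in both cases, and $|\nu-s|\asymp v\log(2/\delta)$. This also gives the estimate of $v$ stated after the theorem.

(i) Apply Theorem 1.5 with $\alpha=\pi s/N$, and let $N\to\infty$. Then $N^2A\to t^2$, $n\to t$, $D\to1$ and $\mu\to1$. Formulas (7.1) become
$$
\nu=s(\mathbf E-\delta\mathbf K),\qquad V=t(\mathbf E'-m\mathbf K').
$$
The limit of $I$ is homogeneous of degree two in $(t,\nu)$. By (7.3), it satisfies $t\,\partial_tI=n^2\delta$ and $\partial_\nu I=-2V$. Euler's identity gives $I=\frac12n^2\delta-\nu V$.

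(ii) Count the points in the complementary arc: $P_N(k,\pi s/N)=P_N(N-k,\pi-\pi s/N)$. Apply Theorem 1.5 to the right-hand side. Its parameter $\nu$ is $N-(k-\hbar/2)$, and its hypothesis becomes $k-\hbar/2>s$.

As $N\to\infty$, we have $n^2D=N^2A(1-A)\to t^2$, $D-m\to0$ and $\mu\to x^2$. Hence $n\to t/\sqrt m$, and (7.1) gives
$$
k-\frac\hbar2=\frac{2n}\pi\mathbf E,\qquad V=n(\mathbf K'-\mathbf E').
$$
With $\nu$ now denoting $k-\hbar/2$, we have $t\,\partial_tI=-n^2\delta$ and $\partial_\nu I=2V$. So $I=\nu V-\frac12n^2\delta$.

The error in Theorem 1.5 is uniform, so Proposition 1.1(a) completes the proof in both cases. ∎

*Proof of Corollary 1.3:* Here $m$ is bounded away from $1$. So $v\asymp s$ and $m=(2\nu/t)(1+O(\nu/t))$. At $\nu=0$ we have $I=t^2/2$ and $\partial_\nu I=-2t$, and
$$
\partial_\nu^2I=\frac{\pi\mathbf K'}{\mathbf K}=\log\frac{8t}\nu+O\Big(\frac\nu t\Big).
$$
Integrate twice and insert the result in (1.4). The error $\log^4s/s$ is absorbed, because $k^3/s+1/k\ge s^{-1/4}$. ∎

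*Proof of Corollary 1.4:* For $0\le y\le s$, let $I(y)$ be the function of case (i) at $\nu=y$, and let $\Phi(y)=\theta I(y)+\gamma y$. Then $\Phi''=\theta\pi\mathbf K'/\mathbf K>0$. The minimum is at the point $y=\nu$ of the corollary, where $\beta V=\gamma$. The minimum value is $\frac\theta2t^2\delta+\frac12\gamma\nu$.

By homogeneity, $\Phi(0)=\theta t^2/2$ and $\Phi(s)=\gamma s$ both exceed the minimum by at least $cs^2$. So the terms with $k<v_0$ are negligible, by Proposition 1.1(b). For small $\epsilon$, so are the terms with $k\ge(1-\epsilon)s$, whose sum is at most $e^{-\gamma(1-\epsilon)s}$.

Theorem 1.2 applies to all other terms. For them $\Phi''\ge c$, and $Q$ lies between two powers of $s$. So only the terms with $|k-\nu|\le\log s$ matter. Each of these equals
$$
Q(m,t\delta,1)\,e^{-\Phi(\nu)+\gamma\hbar/2}\exp\Big(-\frac{\theta\pi\mathbf K'}{2\mathbf K}\Big(k+\frac\hbar2-\nu\Big)^2\Big)\Big(1+O\Big(\frac{\log^4s}s\Big)\Big).
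$$
Extend the sum to all $k\in\mathbb Z$ and apply Poisson summation. ∎

## 7 Appendix: elliptic integrals

The substitution $q=Ax^2/\mu(x)$ gives
$$
\frac{q-B}{A-q}=\frac1D\,\frac{x^2-m}{1-x^2},\qquad\frac{dq}{\sqrt{q(1-q)}}=\frac{2\sqrt{A(1-A)}}\mu\,dx .
$$
Consequently
$$
\nu=\frac{2n}\pi\int_0^{\sqrt m}\sqrt{\frac{m-x^2}{1-x^2}}\,\frac{dx}\mu,\qquad
N-\nu=\frac{2n}\pi\int_1^\infty\sqrt{\frac{x^2-m}{x^2-1}}\,\frac{dx}\mu,\qquad
V=n\int_{\sqrt m}^1\sqrt{\frac{x^2-m}{1-x^2}}\,\frac{dx}\mu .\tag{7.1}
$$
The middle formula says that $-\operatorname{Im}H_0/(\pi\mu)$ has total mass $N$ on the real line. This is Poisson's formula for $\operatorname{Im}H_0$ at the zero $i\cot(\alpha/2)$ of $\mu$.

Differentiate (1.5), written as loop integrals, and use
$$
d\Big(\frac{x\sigma}{1-x^2}\Big)=\Big(x^2+\frac{x^2-m}{1-x^2}\Big)\frac{dx}\sigma .
$$
The partial derivatives in the variables $(A,B)$ are
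$$
\nu_B=\frac{N^2\mathbf K}{\pi n},\qquad\nu_A=-\frac{N^2(\mathbf K-\mathbf E)}{\pi nD},\qquad V_B=-\frac{N^2\mathbf K'}{2n},\qquad V_A=\frac{N^2\mathbf E'}{2nD}.\tag{7.2}
$$
Legendre's relation gives $V_A\nu_B-V_B\nu_A=N^2/(4A(1-A))$. Since $V$ vanishes at $B=A$, we obtain
$$
\dot I=\frac{N^2}2(A-B)=\frac{n^2\delta}2,\qquad\partial_\nu I=-2V,\qquad\partial_\nu^2I=\frac{\pi\mathbf K'}{\mathbf K}.\tag{7.3}
$$

Next, $\frac1{2\pi i}\oint dx/\sigma=2\mathbf K/\pi$. Differentiating in $m$ gives $\lambda=2\,\partial_m\log\mathbf K>0$. The standard formula for $\partial_m\mathbf K$ and the hypergeometric equation for $\mathbf K$ then give
$$
\langle1-x^2\rangle=\frac{\mathbf E}{\mathbf K}=\delta(1+m\lambda),\qquad\Big\langle\frac1{1-x^2}\Big\rangle=1+m\lambda,\qquad\Big\langle\frac1{(x^2-m)^2}\Big\rangle=\frac{1-2(1-2m)\lambda}{3m\delta}.\tag{7.4}
$$
At fixed $\nu$, (7.2) gives $\dot B=A(1-B)(1-\mathbf E/\mathbf K)$. Hence
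$$
\begin{aligned}
(\log m)^{\cdot}&=-\delta(A+D\lambda),&\qquad(\log\mathbf K)^{\cdot}&=\tfrac12m\lambda\,(\log m)^{\cdot},\\
(\log D)^{\cdot}&=-(1-D)(1+m\lambda),&(\log v)^{\cdot}&=\tfrac12\big(D+(1+D)m\lambda\big).
\end{aligned}\tag{7.5}
$$
Finally,
$$
(1-x^2)\mu\ell^2=\frac1{1-x^2}+\frac{\delta mD}{(x^2-m)^2}+\frac{D+Am\delta}{x^2-m}.
$$
Averaging with (7.4) and comparing with (7.5), we find
$$
3\big\langle(1-x^2)\mu\ell^2\big\rangle=3+D+\lambda(6m+D+mD)=\Big(\log\frac{v^8}{mD^2}\Big)^{\cdot}.\tag{7.6}
$$
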